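\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\lrc}{\lambda_{\mathrm{rc}}}
\newcommand{\lqc}{\lambda_{\mathrm{qc}}}
\newcommand{\lcx}{\lambda_{\mathrm{cx}}}

\begin{document}
\title{The Gap Between Rank-One Convexity and Quasiconvexity in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We measure how far rank-one convexity is from quasiconvexity on $m\times n$ matrices. For a convex function $\Phi$, homogeneous of degree $p$, we compare the least values of $\lambda$ for which $\lambda|A|^p-\Phi(A)$ has each of the two properties. The largest possible ratio has order $n$ for quartic forms when $m\ge 2^n$, and for $p=2$ when $m\ge(n\log 4n)^2$. For matrices of every shape it equals $\min(m,n)$ up to a polylogarithmic factor, with $p$ of logarithmic size. The ratio between the thresholds for ordinary convexity and for rank-one convexity has the same order. We also construct periodic gradients whose correlation with every laminate is $O(n^{-1/2})$, which is the smallest order possible.
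\end{abstract}
\maketitle

\section{Introduction}
Let $\R^{m\times n}$ be the space of real $m\times n$ matrices, with the inner product $\ip{A}{B}=\operatorname{tr}A^TB$ and the norm $|A|$. Let $\T^n=(\R/2\pi\mathbb{Z})^n$ carry its uniform probability measure. We consider three notions of convexity for a continuous function $f:\R^{m\times n}\to\R$. The first is ordinary convexity. The function is \emph{quasiconvex} if
\[
f(A)\le\int_{\T^n}f(A+\nabla v(x))\,dx
\]
for every $A$ and every smooth $v:\T^n\to\R^m$. It is \emph{rank-one convex} if
\[
t\longmapsto f(A+t\,a\otimes b)
\]
is convex for all $A$, all $a\in\R^m$ and all $b\in\R^n$. One has
\[
\text{convex}\ \Longrightarrow\ \text{quasiconvex}\ \Longrightarrow\ \text{rank-one convex}.
\]

Morrey \cite{morrey} showed that quasiconvexity governs the weak lower semicontinuity of variational integrals, and he asked whether the second implication can be reversed. It can be reversed for quadratic forms; see \cite{dac}. \v{S}ver\'ak \cite{sverak} found a counterexample for $m\ge3$ and $n\ge2$. Milton \cite{milton} derived from it a finite set whose rank-one convex and quasiconvex hulls differ, Kristensen \cite{kris} used it to rule out a local description of quasiconvexity, and Grabovsky \cite{grab} found a homogeneous counterexample on $8\times2$ matrices.

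These results separate the two notions without saying how far apart they can be. They leave room for an approximate positive answer to Morrey's question: \emph{is there an absolute constant $\Lambda$ such that, for convex homogeneous $\Phi$, rank-one convexity of $|A|^p-\Phi$ forces quasiconvexity of $\Lambda|A|^p-\Phi$?} We are not aware of earlier work that decides this. We show that there is no such constant, and we determine how fast the best $\Lambda$ grows with the dimension. It is essential here that the reference function is the fixed, orthogonally invariant function $|A|^p$. If one could adapt it to $\Phi$, large ratios would already come from the penalization in \cite{sverak}.

The question also has a practical side. Since quasiconvexity is hard to test, the quasiconvex envelope of a multi-well energy \cite{bj} is often replaced in computations by its rank-one convex envelope \cite{dolz}. We exhibit wells for which this substitute captures only a fraction of order $1/n$ of the energy that relaxation removes.

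\section{Main Theorems}
Throughout, $r=\min(m,n)\ge2$, and $c,C,C_1,\dots$ are positive absolute constants. Fix $p\ge2$, and let $\Phi:\R^{m\times n}\to[0,\infty)$ be convex and positively homogeneous of degree $p$. Define
\[
\lrc(\Phi)=\inf\{\lambda\ge0 \mid \lambda|A|^p-\Phi(A)\ \text{is rank-one convex}\}.
\]
Define $\lqc(\Phi)$ and $\lcx(\Phi)$ in the same way with quasiconvexity and convexity. Then $\lrc\le\lqc\le\lcx$. The quantity we study is
\[
\Lambda_p(m,n)=\sup\Bigl\{\frac{\lqc(\Phi)}{\lrc(\Phi)}\Bigm| 0<\lrc(\Phi)<\infty\Bigr\}\ge1 .
\]

\begin{theorem}\label{quartic}
If $m\ge2^n$, then
\[
\frac{n}{49}\le\Lambda_4(m,n)\le n+2 .
\]
The lower bound is given by an explicit quartic form $\Phi$, an average of fourth powers of linear forms.
\end{theorem}

\begin{theorem}\label{quadratic}
If $m\ge(n\log4n)^2$, then
\[
cn\le\Lambda_2(m,n)\le n .
\]
\end{theorem}

\begin{theorem}\label{allshapes}
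There is an absolute constant $C_0\ge3$ such that for all $m,n\ge2$ and $p=C_0\log r$,
\[
\frac{c\,r}{\log^4r}\le\Lambda_p(m,n)\le r+p-2 .
\]
\end{theorem}

All three upper bounds hold for the larger ratio $\lcx/\lrc$ as well. So in the worst case rank-one convexity says essentially no more about quasiconvexity than it says about convexity.

The last theorem expresses this in terms of wells and of measures. Write $RW$ and $QW$ for the largest rank-one convex and the largest quasiconvex function below $W$. For a nonconstant smooth $v:\T^n\to\R^m$ put
\[
\rho(v)=\sup\frac{\E\ip{X}{\nabla v(Y)}}{(\E|X|^2)^{1/2}\,(\E|\nabla v(Y)|^2)^{1/2}} .
\]
The supremum is over all random pairs $(X,Y)$ in which $Y$ is uniform on $\T^n$ and the law of $X$ is a laminate with barycenter $0$ (see Section 3.1), other than the point mass. If the law of $\nabla v(Y)$ is itself a laminate, then $\rho(v)=1$.

\begin{theorem}\label{wells}
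\textup{(a)} Let $K$ be a compact subset of the unit sphere of $\R^{m\times n}$, and let $W=\operatorname{dist}^2(\cdot,K)$, so that $W(0)=1$. If $QW(0)=0$, then $RW(0)\le1-1/r$. For $m\ge2^n$ there is such a set with
\[
QW(0)=0\qquad\text{and}\qquad RW(0)\ge1-\frac{49}{n}.
\]
\textup{(b)} Every $v$ satisfies $\rho(v)\ge r^{-1/2}$. For $m\ge(n\log4n)^2$ there is a $v$ with $\rho(v)\le Cn^{-1/2}$.
\end{theorem}

We do not determine the exact order when $p$ is fixed and the matrices are square. Applying Theorem \ref{quadratic} to a block of columns gives
\[
c\,\sqrt n/\log n\le\Lambda_2(n,n)\le n .
\]

Section 3 lists the known results that we use, and Section 4 describes the arguments informally. Theorems \ref{quartic}, \ref{quadratic}, \ref{allshapes} and \ref{wells} are proved in Sections 5, 6, 7 and 8, in that order.

\section{Preliminaries}
\subsection{Gradients, Laminates and Martingales}
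Testing quasiconvexity at $A=0$ shows that every nonconstant smooth $v:\T^n\to\R^m$ gives
\begin{equation}\label{test}
\lqc(\Phi)\ge\int\Phi(\nabla v)\Big/\int|\nabla v|^p .
\end{equation}

A compactly supported probability measure $\mu$ with barycenter $\bar\mu$ is a \emph{laminate} if $f(\bar\mu)\le\int f\,d\mu$ for all rank-one convex $f$. Pedregal \cite{ped} showed that these are the limits of the measures obtained by repeated splitting along rank-one lines. We need only the definition.

Let $\varepsilon_1,\varepsilon_2,\dots$ be independent uniform signs. By a \emph{rank-one martingale} we mean a finite, possibly empty, sum
\[
X=\sum_t\varepsilon_tD_t ,
\]
where $D_t$ is a matrix of rank at most one depending on $\varepsilon_1,\dots,\varepsilon_{t-1}$. Then $\E|X|^2=\sum_t\E|D_t|^2$. For the connection between laminates and martingale inequalities see \cite{bsv}.

\subsection{Smoothness of $L^q$}
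For $q\ge2$ and $f,g\in L^q$ one has \cite{bcl}
\begin{equation}\label{smooth}
\tfrac12\bigl(\|f+g\|_q^2+\|f-g\|_q^2\bigr)\le\|f\|_q^2+(q-1)\|g\|_q^2 .
\end{equation}
Let $\mathcal Y$ be a finite set with $q=\log|\mathcal Y|\ge2$. On $\R^{\mathcal Y}$ we have $\|z\|_\infty\le\|z\|_q\le e\|z\|_\infty$. If $z_t\in\R^{\mathcal Y}$ depends on $\varepsilon_1,\dots,\varepsilon_{t-1}$, iterating \eqref{smooth} therefore gives the standard bound
\begin{equation}\label{max}
\E\Bigl\|\sum_t\varepsilon_tz_t\Bigr\|_\infty^2\le e^2\log|\mathcal Y|\,\sum_t\E\|z_t\|_\infty^2 .
\end{equation}

\subsection{Gaussian Projections}
For a bounded set $S\subset\R^D$ let $\gamma(S)=\E\sup_{w\in S}|\ip{g}{w}|$, where $g$ is a standard Gaussian vector. Let $P$ be an $m\times D$ matrix with independent centered Gaussian entries of variance $1/m$. The matrix deviation inequality \cite[Theorem 9.1.1]{ver} states that
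\begin{equation}\label{dev}
\E\sup_{w\in S}\bigl|\,|Pw|-|w|\,\bigr|\le C\gamma(S)/\sqrt m .
\end{equation}
We also use Dudley's inequality \cite[Theorem 8.1.3]{ver}. If $S=-S$, and $\mathcal N(t)$ is the least number of balls of radius $t$ covering $S$, then $\gamma(S)\le C\int_0^\infty\sqrt{\log\mathcal N(t)}\,dt$.

\section{Outline of Proofs}
The upper bounds come from the singular value decomposition. Every matrix is a sum of $r$ orthogonal matrices of rank at most one. Hence a positive semidefinite quadratic form that is small in rank-one directions is at most $r$ times larger in any direction.

All the lower bounds start from the map
\[
u(y)=(\cos y_1,\sin y_1)\otimes\dots\otimes(\cos y_n,\sin y_n)\in\R^{2^n}.
\]
Its gradient $G(y)$ has $n$ orthonormal columns. So the normalized inner product of $G(y)$ with any rank-one matrix is at most $n^{-1/2}$. We want a convex function that is large on the orbit $\{G(y)\}$ and has small second derivatives in rank-one directions. The obvious candidate $\max_y\ip{A}{G(y)}$ has corners. As in the work of Barvinok \cite{barv}, we replace the maximum over the orbit by an $L^q$ norm. The exponent $q=2$ cannot work, because it produces a quadratic form. The exponent $q=4$ does work. The inequality that we need factors over the $n$ circles, and it remains true, up to a bounded factor, after a small imaginary shift of $y$. Cauchy's formula then bounds every directional derivative with a constant independent of $n$.

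To reduce the number of rows we compose $u$ with a Gaussian projection. When $m$ is about $n^2$, each step of a rank-one martingale can be lifted to the large space with a small error, and \eqref{max} controls the sum of the errors. When $m$ is about $n$ these errors are too large for this argument. We then return to the maximum over the orbit, which is smooth near the orbit. Raising it to a power of order $\log r$ makes the region containing the corners negligible.

\section{Quartic Forms}
This section proves Theorem \ref{quartic}, along with the upper bounds in Theorems \ref{quadratic} and \ref{allshapes}.

\subsection{Proof of the Upper Bound}
\begin{lemma}\label{upper}
For all $m,n$ and $p\ge2$ we have $\lcx(\Phi)\le(r+p-2)\,\lrc(\Phi)$.
\end{lemma}
\begin{proof}
For $A\ne0$,
\begin{equation}\label{hess}
D^2|A|^p[X,X]=p|A|^{p-2}\Bigl(|X|^2+(p-2)\frac{\ip{A}{X}^2}{|A|^2}\Bigr).
\end{equation}
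Suppose that $\lambda|A|^p-\Phi$ is rank-one convex. Convolve with a smooth, compactly supported probability density. This preserves convexity and rank-one convexity. At a fixed point, let $Q$ and $S$ be the Hessian forms of the smoothed $\Phi$ and $|A|^p$, and let $w$ be the value of the smoothed $p|A|^{p-2}$. Then $Q\ge0$, and $Q\le\lambda S$ on rank-one matrices.

Write $X=\sum_{i=1}^r\sigma_iX_i$ with $\sigma_i\ge0$ and orthonormal $X_i$ of rank one. By \eqref{hess} and Bessel's inequality,
\[
\sum_iS(X_i)\le(r+p-2)\,w,\qquad S(X)\ge w|X|^2 .
\]
Since $Q^{1/2}$ is a seminorm,
\[
Q(X)\le\Bigl(\sum_i\sigma_iQ(X_i)^{1/2}\Bigr)^2\le\lambda|X|^2\sum_iS(X_i)\le(r+p-2)\,\lambda\,S(X).
\]
So every smoothing of $(r+p-2)\lambda|A|^p-\Phi$ is convex, and hence the function itself is convex.
\end{proof}

In particular $\lrc(\Phi)>0$ whenever $\Phi\ne0$.

\subsection{Proof of the Lower Bound}
Let $u$ be the map of Section 4 and $G=\nabla u$. Let $J_j$ be the rotation by $\pi/2$ in the $j$-th factor of $(\R^2)^{\otimes n}$. These operators are orthogonal and skew-symmetric, and they commute. The $j$-th column of $G(y)$ is $J_ju(y)$, and the columns are orthonormal. For $a\in\R^{2^n}$ put
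\[
g_a(y)=\ip{a}{u(y)},\qquad\kappa=(3/8)^{n/4}.
\]
Since $g_{u(x)}(y)=\prod_j\cos(y_j-x_j)$, we have $\|g_{u(x)}\|_4=\kappa$ in $L^4(\T^n)$.

\begin{lemma}\label{key}
For all $a\in\R^{2^n}$ and all unit vectors $b\in\R^n$,
\[
\|g_a\|_4\le\kappa|a|,\qquad\|\partial_bg_a\|_4\le\sqrt{6e}\,\kappa|a| .
\]
\end{lemma}
\begin{proof}
We begin with one circle. For a unit vector $(a_1,a_2)\in\mathbb C^2$ write
\[
\varphi(y)=a_1\cos y+a_2\sin y=\frac{\alpha e^{iy}+\beta e^{-iy}}{\sqrt2},\qquad|\alpha|^2+|\beta|^2=1 .
\]
Put $\omega=|\beta|^2-|\alpha|^2$. For real $t$,
\[
\int_\T|\varphi(y+it)|^4dy=\frac14\Bigl((\cosh2t+\omega\sinh2t)^2+\frac{1-\omega^2}{2}\Bigr).
\]
By the Cauchy--Schwarz inequality,
\[
(\cosh2t+\omega\sinh2t)^2\le(1+\omega^2/2)(1+3\sinh^22t).
\]
The integral is therefore at most
\begin{equation}\label{circle}
\tfrac38(1+3\sinh^22t)\le\tfrac38\cosh^62t\le\tfrac38e^{12t^2}.
\end{equation}

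We claim that for all $t\in\R^n$,
\begin{equation}\label{shift}
\|g_a(\cdot+it)\|_4\le\kappa\,e^{3|t|^2}|a| .
\end{equation}
Write $g_a(y+it)=f_1\cos(y_n+it_n)+f_2\sin(y_n+it_n)$. Here $f_1$ and $f_2$ are shifted functions of the same kind in $n-1$ variables, whose coefficients are the two halves of $a$. Integrating over $y_n$ by \eqref{circle} and using the triangle inequality in $L^2$, we get
\[
\|g_a(\cdot+it)\|_4^2\le(\tfrac38)^{1/2}e^{6t_n^2}\,\bigl\||f_1|^2+|f_2|^2\bigr\|_2\le(\tfrac38)^{1/2}e^{6t_n^2}\bigl(\|f_1\|_4^2+\|f_2\|_4^2\bigr).
\]
So \eqref{shift} follows by induction. The case $t=0$ is the first assertion. For the second we use Cauchy's formula
\[
\partial_bg_a(y)=\frac1{2\pi i}\oint_{|z|=s}g_a(y+zb)\,\frac{dz}{z^2}.
\]
Real translations preserve the $L^4$ norm, so \eqref{shift} gives $\|\partial_bg_a\|_4\le\kappa|a|\,e^{3s^2}/s$. Take $s^2=1/6$.
\end{proof}

Define a seminorm on $\R^{2^n\times n}$ and a number $\eta$ by
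\[
N(A)=\frac{1}{\kappa\sqrt n}\Bigl(\int_{\T^n}\ip{A}{G(y)}^4dy\Bigr)^{1/4},\qquad\eta=\frac{18e}{n}<\frac{49}{n}.
\]
When $m>2^n$ we regard $u$ as a map into $\R^m$, so that $N$ ignores the extra rows.

\begin{lemma}\label{N}
The seminorm $N$ has the following properties.
\begin{enumerate}
\item $n^{-1/2}|\ip{A}{G(x)}|\le N(A)\le|A|$ for all $A$ and $x$, and $N(G(x))=|G(x)|$.
\item $N(D)^2\le\eta|D|^2/3$ if $D$ has rank one.
\item The function $\eta|A|^2-N(A)^2$ is rank-one convex.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $m=2^n$. If $A$ has columns $A_j$, then $\ip{A}{G(y)}=g_a(y)$ with $a=-\sum_jJ_jA_j$. Since $|a|\le\sqrt n|A|$, Lemma \ref{key} gives $N(A)\le|A|$. For $A=G(x)$ we have $a=nu(x)$, so $N(G(x))=\sqrt n=|G(x)|$. By the Hahn--Banach theorem there is a linear functional $\ell$ with $|\ell|\le N$ and $\ell(G(x))=\sqrt n$. Its Euclidean norm is at most $1$, which forces $\ell=n^{-1/2}\ip{\cdot}{G(x)}$. This proves (1).

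We have $\ip{a\otimes b}{G(y)}=\partial_bg_a(y)$, so (2) is the second assertion of Lemma \ref{key}. By (2) and \eqref{smooth} with $q=4$, every $D$ of rank one satisfies
\[
\tfrac12\bigl(N(A+D)^2+N(A-D)^2\bigr)\le N(A)^2+\eta|D|^2 .
\]
Thus the continuous function in (3) is midpoint convex on rank-one lines.
\end{proof}

Now take the quartic form $\Phi=N^4$. For $D$ of rank one, the Cauchy--Schwarz inequality, Lemma \ref{N} and \eqref{hess} give
\[
D^2\Phi(A)[D,D]\le12N(A)^2N(D)^2\le4\eta|A|^2|D|^2\le\eta\,D^2|A|^4[D,D].
\]
Hence $\lrc(\Phi)\le\eta$. On the other hand $\Phi(\nabla u)=|\nabla u|^4$ everywhere, so $\lqc(\Phi)\ge1$ by \eqref{test}. This proves Theorem \ref{quartic}.

\section{Integrands of Degree Two}
We prove the lower bound of Theorem \ref{quadratic}. Since $\Lambda_2\ge1$, we may assume $n\ge32$. Put $H=n\log4n$, so that $m\ge H^2$.

\subsection{Choice of the Projection}
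Let $\mathcal Y\subset\T^n$ be the grid with $4n$ equally spaced points on each circle. Then $\log|\mathcal Y|=H$. Let $y(x)$ be a grid point nearest to $x$. For $b\in\R^n$ the $j$-th column of $\partial_bG$ is $J_jGb$, so $|\partial_bG|=\sqrt n|b|$. Consequently
\begin{equation}\label{grid}
|G(x)-G(y(x))|\le\sqrt n\cdot\frac{\pi\sqrt n}{4n}<1 .
\end{equation}
Let $V$ be the convex hull of the vectors $G(y)b$ with $y\in\mathcal Y$ and $|b|\le1$, and put $\delta=\sqrt{H/m}$.

\begin{lemma}\label{proj}
There is an $m\times2^n$ matrix $P$ such that:
\begin{enumerate}
\item $I:=\int|PG(x)|^2dx\ge n/2$;
\item $\int|PG(x)-PG(y(x))|^2dx\le4$;
\item for every $a\in\R^m$ one can write $P^Ta=a'+a''$, where
\[
|a'|\le C_1|a|\qquad\text{and}\qquad\max_{w\in V}|\ip{a''}{w}|\le C_1\delta|a| .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Take $P$ as in Section 3.3. We show that each property fails with probability at most $1/4$.

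The matrix $\Sigma=\int GG^T$ is an average of orthogonal projections of rank $n$. So $I=\operatorname{tr}P\Sigma P^T$ has mean $n$ and variance $2\operatorname{tr}\Sigma^2/m\le2n/m$. By Chebyshev's inequality, (1) fails with probability at most $8/(nm)$. The integral in (2) has mean at most $1$ by \eqref{grid}, and Markov's inequality applies.

For each $y$ the function $g\mapsto|G(y)^Tg|$ is $1$-Lipschitz and has Gaussian mean at most $\sqrt n$. Gaussian concentration then gives
\[
\gamma(V)\le\sqrt n+\sqrt{2H}\le3\sqrt H .
\]
Let $S=\{w\in V\mid|w|\le\delta\}$. By \eqref{dev} and Markov's inequality, with probability at least $3/4$ we have $|Pw|\le C_1\delta$ on $S$. The support function of $S$ is the infimal convolution of the support functions of $V$ and of the ball of radius $\delta$. Hence
\[
\min_{a'+a''=P^Ta}\Bigl(\delta|a'|+\max_{w\in V}\ip{a''}{w}\Bigr)=\max_{w\in S}\ip{a}{Pw}\le C_1\delta|a| .
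\]
Since $V=-V$, this gives (3).
\end{proof}

Fix such a $P$, and define a seminorm on $\R^{m\times n}$ by
\[
h(A)=\max_{y\in\mathcal Y}|\ip{A}{PG(y)}| .
\]

\begin{lemma}\label{mart}
There is an absolute constant $L$ such that $\E h(X)^2\le L\,\E|X|^2$ for every rank-one martingale $X$ in $\R^{m\times n}$.
\end{lemma}
\begin{proof}
Write $X=\sum_t\varepsilon_t\,a_t\otimes b_t$ with $|b_t|=1$, and split $P^Ta_t=a_t'+a_t''$ as in Lemma \ref{proj}. All these vectors depend only on $\varepsilon_1,\dots,\varepsilon_{t-1}$. Then
\[
\ip{X}{PG(y)}=\ip{X'}{G(y)}+\sum_t\varepsilon_t\ip{a_t''}{G(y)b_t},
\]
where $X'=\sum_t\varepsilon_t\,a_t'\otimes b_t$ is a rank-one martingale in $\R^{2^n\times n}$. Part (3) of Lemma \ref{N}, applied at each step, gives $\E N(X')^2\le\eta\,\E|X'|^2$. By part (1) of that lemma,
\[
\E\max_y\ip{X'}{G(y)}^2\le n\eta\,\E|X'|^2\le49C_1^2\,\E|X|^2 .
\]
By \eqref{max} and $H\delta^2=H^2/m\le1$,
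\[
\E\max_{y\in\mathcal Y}\Bigl|\sum_t\varepsilon_t\ip{a_t''}{G(y)b_t}\Bigr|^2\le e^2H\,C_1^2\delta^2\,\E|X|^2\le e^2C_1^2\,\E|X|^2 .
\]
We can take $L=2(49+e^2)C_1^2$.
\end{proof}

\subsection{Proof of the Lower Bound}
We turn Lemma \ref{mart} into a function by the extremal construction used by Pisier \cite{pisier} and Burkholder \cite{burk}. Put
\[
\Phi(A)=\sup_X\ \E\bigl[h(A+X)^2-2L|X|^2\bigr],
\]
where $X$ runs over all rank-one martingales. The choice $X=0$ gives $\Phi\ge h^2$, and Lemma \ref{mart} gives $\Phi\le2h^2$. As a finite supremum of convex functions, $\Phi$ is convex and continuous. Rescaling $X$ shows that it is homogeneous of degree $2$.

Let $D$ have rank one. A first step $\pm D$ can be followed by an arbitrary rank-one martingale, chosen according to the sign. Therefore
\[
\Phi(A)\ge\tfrac12\bigl(\Phi(A+D)+\Phi(A-D)\bigr)-2L|D|^2 .
\]
This says that
\begin{equation}\label{rc2}
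2L|A|^2-\Phi(A)\quad\text{is rank-one convex},
\end{equation}
so $\lrc(\Phi)\le2L$.

Let $v=Pu$. By Lemma \ref{proj}, the Cauchy--Schwarz inequality and $I\ge16$,
\[
\int h(\nabla v)\ge\int\ip{PG(x)}{PG(y(x))}\,dx\ge I-2\sqrt I\ge I/2 .
\]
Thus $\int\Phi(\nabla v)\ge I^2/4$, and \eqref{test} gives $\lqc(\Phi)\ge I/4\ge n/8$. This proves Theorem \ref{quadratic}.

\section{Matrices of Arbitrary Shape}
We prove the lower bound of Theorem \ref{allshapes}. We may assume that $r$ exceeds a large absolute constant. Put $k=\lfloor r/\log^3r\rfloor$. In this section $u$ denotes the map of Section 4 in $k$ variables.

\subsection{Choice of the Projection}
The operators $J_1,\dots,J_k$ have a common complex orthonormal eigenbasis indexed by $\xi\in\{\pm1\}^k$, in which $J_j$ acts as $i\xi_j$. Every coordinate of $u(y)$ in this basis has modulus $2^{-k/2}$. Hence, for unit vectors $b_1,\dots,b_s\in\R^k$ and uniformly distributed $\xi$,
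\begin{equation}\label{khin}
|\partial_{b_1}\cdots\partial_{b_s}u(y)|^2=\E\prod_{i=1}^s\ip{\xi}{b_i}^2\le(2s-1)!!,
\end{equation}
by the inequalities of H\"older and Khintchine.

Let $\mathcal V$ consist of the vectors $\pm\partial_d^s\partial_bu(y)$, where $s\in\{0,1,2\}$, $y\in\T^k$, and $b,d\in\R^k$ are unit vectors. By \eqref{khin} these vectors are bounded, and are Lipschitz functions of $(y,b,d)$, with absolute constants. So for $t\le1$ the set $\mathcal V$ is covered by $(C\sqrt k/t)^{3k}$ balls of radius $t$. Dudley's inequality gives $\gamma(\mathcal V)\le C\sqrt{k\log k}$. We apply \eqref{dev} to $\mathcal V+\mathcal V$ and polarize. Since $m\ge r$, we obtain an $m\times2^k$ matrix $P$ with
\[
|\ip{Pw}{Pw'}-\ip{w}{w'}|\le\epsilon:=\frac{C_2}{\log r}\qquad\text{for all }w,w'\in\mathcal V .
\]

Let $v=k^{-1/2}Pu$, regarded as a function on $\T^n$ that depends on the first $k$ variables only, and let $B(y)=\nabla v(y)\in\R^{m\times n}$. Averaging over the $k$ nonzero columns gives, for every unit $d\in\R^k$,
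\begin{gather}
\Bigl|\ip{B(y)}{B(y')}-\prod_{j=1}^k\cos(y_j-y_j')\Bigr|\le\epsilon,\label{B1}\\
|\partial_dB|^2\le1+\epsilon,\qquad|\partial_d^2B|\le2,\qquad\ip{B}{\partial_d^2B}\le-1+\epsilon .\label{B2}
\end{gather}
Here we used $|\partial_d\partial_ju|=1$, $|\partial_d^2\partial_ju|^2\le3$ and $\ip{\partial_ju}{\partial_d^2\partial_ju}=-1$. Moreover, by \eqref{khin}, every rank-one matrix $X$ with $|X|=1$ satisfies
\begin{equation}\label{B3}
|\ip{X}{B}|\le2/\sqrt k,\qquad|\ip{X}{\partial_dB}|\le2/\sqrt k .
\end{equation}

\subsection{The Support Function Near the Orbit}
In this section let $h(A)=\max_{y\in\T^k}\ip{A}{B(y)}$. This is a seminorm, because $B(y+\pi e_1)=-B(y)$. Put $\theta=1-10^{-4}$. We may assume $\epsilon\le10^{-4}$.

\begin{lemma}\label{local}
The function $h$ is smooth on the open cone $\{h(A)>\theta|A|\}$. At unit points $A$ of this cone, and for $|X|=1$,
\[
|Dh[X]|\le2,\qquad0\le D^2h[X,X]\le8 .
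\]
If $X$ also has rank one, then
\[
|Dh[X]|\le2/\sqrt k,\qquad D^2h[X,X]\le8/k .
\]
\end{lemma}
\begin{proof}
Let $|A|=1$, and call $y\in\R^k$ \emph{good} if $\ip{A}{B(y)}>\theta$. For good $y$ we have $|A-B(y)|^2<2+\epsilon-2\theta$, so $|A-B(y)|<0.02$. Fix a good point $y_0$. Any other good $y$ has $|B(y)-B(y_0)|<0.04$, and \eqref{B1} gives
\[
\prod_j\cos(y_j-y_{0,j})\ge1-2\epsilon-0.0008\ge0.999 .
\]
Write $y-y_0=z+\pi w$ with $w\in\mathbb Z^k$ and $|z_j|\le\pi/2$. The product is positive, so $\sum_jw_j$ is even and $\pi w$ is a period of $B$. Since $\cos t\le e^{-t^2/2}$ for $|t|\le\pi/2$, we also get $|z|<0.05$. Thus, modulo periods, all good points lie within $0.05$ of $y_0$.

On the ball $|y-y_0|\le0.1$ we have $|A-B(y)|<0.13$ by \eqref{B2}. So on this ball, for unit $d$,
\[
\partial_d^2\ip{A}{B(y)}\le-1+\epsilon+2|A-B(y)|<-0.7 .
\]
Let $A'$ be close to $A$. Every maximizer of $\ip{A'}{B(\cdot)}$ is good for $A$, and the Hessian $M$ of this function is at most $-\frac12\mathrm{Id}$ on the ball. The maximizer $y$ is therefore unique modulo periods and nondegenerate. By the implicit function theorem it depends smoothly on $A'$. Differentiating, we find
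\[
Dh[X]=\ip{X}{B(y)},\qquad D^2h[X,X]=\zeta^T(-M)^{-1}\zeta\le2|\zeta|^2,
\]
where $\zeta=\nabla_y\ip{X}{B(y)}$. Now apply \eqref{B1}, \eqref{B2} and \eqref{B3}.
\end{proof}

\subsection{Proof of the Lower Bound}
Fix absolute constants $\theta<\theta_1<\theta_2<1$ and a smooth function $\chi:\R\to[0,1]$ that vanishes on $(-\infty,\theta_1]$ and equals $1$ on $[\theta_2,\infty)$. Choose $C_0\ge3$ so that $p=C_0\log r$ satisfies $\theta_2^p\le r^{-2}$. Define $F(0)=0$ and
\[
F(A)=\chi\Bigl(\frac{h(A)}{|A|}\Bigr)h(A)^p,\qquad\Phi(A)=F(A)+\frac{|A|^p}{r}.
\]
Both functions are homogeneous of degree $p>2$, and they are of class $C^2$ by Lemma \ref{local}. We estimate $D^2F(A)[X,X]$ for $|A|=|X|=1$.

If $h(A)<\theta_1$, then $F$ vanishes near $A$. If $\theta_1\le h(A)\le\theta_2$, then Lemma \ref{local} and the product rule give, for large $r$,
\[
|D^2F[X,X]|\le Cp^2\theta_2^{\,p-2}\le1/r .
\]
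If $h(A)>\theta_2$, then $F=h^p$ near $A$, so $D^2F\ge0$. Also $h(A)\le1+\epsilon$, and $p\epsilon=C_0C_2$ is an absolute constant. So in this case, for $X$ of rank one,
\[
D^2F[X,X]\le p(p-1)h^{p-2}\,\frac4k+ph^{p-1}\,\frac8k\le\frac{Cp^2}{k}.
\]

In all three cases $D^2F[X,X]\ge-1/r$, so $\Phi$ is convex by \eqref{hess}. In rank-one directions $D^2\Phi[X,X]\le Cp^2/k$, while $D^2|A|^p[X,X]\ge p$. Therefore
\[
\lrc(\Phi)\le Cp/k .
\]

Finally $h(B(y))\ge|B(y)|^2$, and $|B(y)|\ge\sqrt{1-\epsilon}\ge\theta_2$ for large $r$. Hence
\[
\Phi(B(y))\ge|B(y)|^{2p}\ge(1-\epsilon)^{p/2}|B(y)|^p\ge c\,|B(y)|^p .
\]
By \eqref{test}, $\lqc(\Phi)\ge c$. The ratio of the two thresholds is at least $ck/p$, which has order $r/\log^4r$. This proves Theorem \ref{allshapes}.

\section{Wells and Laminates}
It remains to prove Theorem \ref{wells}.

\subsection{Proof of the General Bounds}
Let $Z$ be a bounded random matrix with mean zero. Let $X$ be obtained from $Z$ by keeping one fixed column (if $r=n$) or one fixed row (if $r=m$) and setting the other entries to zero. We can choose it so that
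\[
\E\ip{X}{Z}=\E|X|^2\ge\E|Z|^2/r .
\]
The matrix $X$ takes values in a linear space of matrices of rank at most one, and rank-one convex functions are convex on such a space. So the law of $X$ is a laminate with barycenter $0$. The choice $Z=\nabla v(Y)$ gives $\rho(v)\ge r^{-1/2}$.

Now let $K$ and $W$ be as in part (a), with $QW(0)=0$. The squared distance to the convex hull of $K$ is a convex function below $W$, so it vanishes at $0$. We may therefore take $Z$ with values in $K$. Then
\[
RW(0)\le\E W(X)\le\E|X-Z|^2=1-\E|X|^2\le1-1/r .
\]

\subsection{Proof of Sharpness}
For part (a) let $K=\{n^{-1/2}G(x)\mid x\in\T^n\}$, with $G$ as in Section 5. This set is the range of the gradient of $n^{-1/2}u$, so $QW(0)=0$. By Lemma \ref{N} and the inequality $2N\le\eta+N^2/\eta$,
\[
W(A)\ge|A|^2-2N(A)+1\ge\Bigl(|A|^2-\frac{N(A)^2}{\eta}\Bigr)+1-\eta .
\]
The right-hand side is rank-one convex by the same lemma. Hence $RW(0)\ge1-\eta\ge1-49/n$.

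For part (b) we may assume $n\ge32$, since $\rho\le1$. Take $v=Pu$, $h$ and $\Phi$ from Section 6, and let $(X,Y)$ be as in the definition of $\rho$. By \eqref{rc2} and the definition of a laminate,
\[
\E h(X)^2\le\E\Phi(X)\le2L\,\E|X|^2 .
\]
By part (2) of Lemma \ref{proj},
\[
\E\ip{X}{\nabla v(Y)}\le\E h(X)+2(\E|X|^2)^{1/2}\le(\sqrt{2L}+2)\,(\E|X|^2)^{1/2}.
\]
Since $\E|\nabla v(Y)|^2=I\ge n/2$, we conclude that $\rho(v)\le Cn^{-1/2}$.

\begin{thebibliography}{99}
\bibitem{bj} J. M. Ball, R. D. James, \textit{Fine phase mixtures as minimizers of energy.} Arch. Rational Mech. Anal. 100 (1987), 13--52.

\bibitem{bcl} K. Ball, E. A. Carlen, E. H. Lieb, \textit{Sharp uniform convexity and smoothness inequalities for trace norms.} Invent. Math. 115 (1994), 463--482.

\bibitem{barv} A. Barvinok, \textit{Estimating $L^\infty$ norms by $L^{2k}$ norms for functions on orbits.} Found. Comput. Math. 2 (2002), 393--412.

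\bibitem{bsv} N. Boros, L. Sz\'ekelyhidi Jr., A. Volberg, \textit{Laminates meet Burkholder functions.} J. Math. Pures Appl. 100 (2013), 687--700.

\bibitem{burk} D. L. Burkholder, \textit{Boundary value problems and sharp inequalities for martingale transforms.} Ann. Probab. 12 (1984), 647--702.

\bibitem{dac} B. Dacorogna, \textit{Direct Methods in the Calculus of Variations.} Second edition, Springer, New York, 2008.

\bibitem{dolz} G. Dolzmann, \textit{Numerical computation of rank-one convex envelopes.} SIAM J. Numer. Anal. 36 (1999), 1621--1635.

\bibitem{grab} Y. Grabovsky, \textit{From microstructure-independent formulas for composite materials to rank-one convex, non-quasiconvex functions.} Arch. Ration. Mech. Anal. 227 (2018), 607--636.

\bibitem{kris} J. Kristensen, \textit{On the non-locality of quasiconvexity.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 16 (1999), 1--13.

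\bibitem{milton} G. W. Milton, \textit{The Theory of Composites.} Cambridge University Press, Cambridge, 2002.

\bibitem{morrey} C. B. Morrey, \textit{Quasi-convexity and the lower semicontinuity of multiple integrals.} Pacific J. Math. 2 (1952), 25--53.

\bibitem{ped} P. Pedregal, \textit{Laminates and microstructure.} European J. Appl. Math. 4 (1993), 121--149.

\bibitem{pisier} G. Pisier, \textit{Martingales with values in uniformly convex spaces.} Israel J. Math. 20 (1975), 326--350.

\bibitem{sverak} V. \v{S}ver\'ak, \textit{Rank-one convexity does not imply quasiconvexity.} Proc. Roy. Soc. Edinburgh Sect. A 120 (1992), 185--189.

\bibitem{ver} R. Vershynin, \textit{High-Dimensional Probability.} Cambridge University Press, Cambridge, 2018.
\end{thebibliography}
\end{document}
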